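\documentclass[reqno,a4paper,oneside]{amsart}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{geometry}
\usepackage{enumerate}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{question}{Question}
\theoremstyle{plain}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{lem}[defn]{Lemma}
\newtheorem{abcthm}{Theorem}
\renewcommand{\theabcthm}{\Alph{abcthm}}
\newtheorem{abccor}[abcthm]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\G}{\Gamma}
\newcommand{\D}{\mathcal{D}}
\newcommand{\scl}{\operatorname{scl}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\test}{\mathsf{test}}
\newcommand{\ready}{\mathsf{ready}}
\newcommand{\pre}{\mathsf{pre}}
\newcommand{\gate}{\mathsf{gate}}

\title[Rationality of scl in right angled Artin groups]{The rationality problem for stable commutator length in right angled Artin groups}
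\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which right angled Artin groups (RAAGs) have rational stable commutator length. If the defining graph contains neither the path on four vertices nor the disjoint union of a square and a point as a full subgraph, then stable commutator length is piecewise rational linear. For every other graph, some element of the commutator subgroup has transcendental stable commutator length. In particular, this happens in $(F_2\times F_2)*\Z$, for every tree that is not a star, and for the pentagon.
\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the stable minimal genus of loops in a right angled Artin group. For an element $g$ in the commutator subgroup of a group $G$, let $\cl(g)$ be the least genus of a connected oriented surface in $BG$ whose single boundary component represents $g$. The \emph{stable commutator length} of $g$ is
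\[
\scl(g)=\lim_{n\to\infty}\frac{\cl(g^n)}{n}.
\]
The definition extends to null-homologous \emph{chains}, which are formal rational combinations of group elements. We call $\scl$ \emph{piecewise rational linear} on $G$ if, on the span of any finitely many null-homologous chains, it is the maximum of finitely many rational linear functions.

A finite simple graph $\G$ defines the right angled Artin group, or RAAG, $A_\G$. It has a generator for each vertex, and two generators commute when they span an edge. Calegari proved that $\scl$ is piecewise rational linear on free groups \cite{CalFree} and on free products of abelian groups \cite{CalSails}. Susse \cite{Susse} and Chen \cite{ChenFree,ChenGraphs} extended this to certain amalgams and graphs of groups. These theorems cover some RAAGs, and they suggest the following questions.

\begin{question}\label{q1}
Is stable commutator length rational in every RAAG?
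\end{question}
\begin{question}\label{q2}
If not, for which graphs is it rational?
\end{question}

Our approach resembles the work of Boyd, Kastenholz and Mutanguha \cite{BKM} on the minimal genus of second homology classes of RAAGs. They compute this genus by trapping it between a linear-algebraic lower bound and surfaces built from pairs of commuting elements, and they encode general surfaces by Van Kampen diagrams. Their lower bound is the rank of a cap product, which does not grow under taking multiples, whereas ours is a linear programming bound. Commuting pairs again supply the matching surfaces. They cost no Euler characteristic, so they can carry arbitrarily large integers from one part of a surface to another.

\subsection{Results}
Let $P_4$ be the path on four vertices, and let $C_4\sqcup K_1$ be the disjoint union of a square and a point. The RAAG of the latter is $(F_2\times F_2)*\Z$.

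\begin{abcthm}\label{thmA}
If neither $P_4$ nor $C_4\sqcup K_1$ is a full subgraph of $\G$, then $\scl$ is piecewise rational linear on $A_\G$.
\end{abcthm}

Each of the two excluded graphs gives a negative answer to Question~\ref{q1}. Throughout the paper we put
\[
\alpha=\sum_{i\ge0}256^{-2^i}.
\]
This number is transcendental by a theorem of Kempner \cite{Kempner}.

\begin{abcthm}\label{thmB}
The commutator subgroup of $(F_2\times F_2)*\Z$ contains an element $g$ with $\scl(g)\in\Q-\alpha/24$.
\end{abcthm}

\begin{abcthm}\label{thmC}
The commutator subgroup of $A_{P_4}$ contains an element $g$ with $\scl(g)\in\Q-\alpha/144$.
\end{abcthm}

Together these give a complete answer to Question~\ref{q2}.

\begin{abcthm}\label{thmD}
For a finite simple graph $\G$, the following are equivalent:
\begin{enumerate}
\item $\scl$ is piecewise rational linear on $A_\G$;
\item every element of $[A_\G,A_\G]$ has rational $\scl$;
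\item no element of $[A_\G,A_\G]$ has transcendental $\scl$;
\item neither $P_4$ nor $C_4\sqcup K_1$ is a full subgraph of $\G$.
\end{enumerate}
\end{abcthm}

By Droms \cite{Droms}, a RAAG is a $3$-manifold group exactly when each component of its graph is a tree or a triangle. A tree that is not a star contains $P_4$, so we obtain:

\begin{abccor}
If $A_\G$ is a $3$-manifold group, then $\scl$ is rational on $A_\G$ if and only if each component of $\G$ is a point, a star or a triangle.
\end{abccor}

\subsection{Future directions and context}
Gromov asked whether $\scl$ is rational in all finitely presented groups, and Zhuang \cite{Zhuang} showed that it is not. His examples come from rotation numbers of circle actions, as do those in \cite[Chapter~5]{CalBook} and \cite{FFL}. The examples here have a different source, and they lie in linear CAT(0) groups.

Much of the earlier work on $\scl$ in RAAGs concerns lower bounds \cite{FST}, culminating in Heuer's sharp gap of $1/2$ \cite{Heuer}. The closest work to ours is that of Chen and Heuer \cite{CH}. They compute $\scl$ for chains supported on the vertex groups, where it is rational, and they show that computing $\scl$ in RAAGs is NP-hard. We leave the following open.

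\begin{question}
Can $\scl$ be computed to arbitrary precision in every RAAG?
\end{question}

Several of our tools are borrowed. Cutting surfaces into polygons and optimising over them is the method of \cite{CalFree,CalSails}, and Dickson's lemma is used for rationality in \cite{ChenFree}. The counting functions of Section~\ref{sec-square} are a variant of Rolli's quasimorphisms \cite{Rolli}. Storing counters as exponents of primes goes back to Minsky \cite{Minsky} and Conway \cite{Conway}.

\subsection{Outline}
Section~\ref{sec-prelim} collects background and expresses $\scl$ through diagrams. Section~\ref{sec-rational} proves Theorem~\ref{thmA}. In Section~\ref{sec-program} we construct an infinite linear program with transcendental value. We realise it in $(F_2\times F_2)*\Z$ in Section~\ref{sec-square}, proving Theorem~\ref{thmB}. In Section~\ref{sec-path} we realise it in $A_{P_4}$, proving Theorems~\ref{thmC} and~\ref{thmD}.

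\section{Preliminaries}\label{sec-prelim}

\subsection{Stable commutator length}
All groups whose $\scl$ we consider are RAAGs. They and their abelianisations are therefore torsion-free. Surfaces are compact and oriented, and $\chi^-$ denotes the Euler characteristic after discarding discs and spheres. We use four standard facts.
\begin{enumerate}[(S1)]
\item For a null-homologous chain $g_1+\dots+g_m$, we have $\scl=\lim-\chi(S_n)/2n$. Here $S_n$ is a connected surface in $BG$ of least genus whose boundary components represent $g_1^n,\dots,g_m^n$.
\item On null-homologous chains, $\scl$ is a seminorm which homomorphisms do not increase. It is unchanged by conjugating a term, or by replacing $g^n$ with $ng$ for $n\in\Z$. Every surface $S$ in $BG$ satisfies $\scl(\partial S)\le-\chi^-(S)/2$.
\item In a direct product, $\scl(\xi)=\max\{\scl(\pr_1\xi),\scl(\pr_2\xi)\}$.
\item In a free product, $\scl(\xi_1+\xi_2)=\scl(\xi_1)+\scl(\xi_2)$ if $\xi_i$ is a chain in the $i$th factor.
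\end{enumerate}
For (S1) and (S2) see \cite[\S2.6]{CalBook}. Facts (S3) and (S4) are the two-vertex cases of the computation for graph products in \cite{CH}. For (S3), note also that $(g,h)-(g,1)-(1,h)$ has zero $\scl$, since the factors commute.

\subsection{Van Kampen diagrams}
Let $B$ be a RAAG, and let $C\le B$ be trivial or generated by a vertex. For a finite set $T$ of \emph{stable letters}, put
\[
G=\langle B,T\mid tg=gt\text{ for }t\in T,\ g\in C\rangle.
\]
Consider a null-homologous chain $\xi=\xi_0+\sum_jx_jw_j$ with $x_j>0$. Here $\xi_0$ is a positive combination of nontrivial elements of $B$. Each $w_j$ is a cyclic word $h_1t_1^{\pm1}\cdots h_kt_k^{\pm1}$, with $k\ge1$ and $h_i\in B$, which is nontrivial in $G$. The occurrences of the $h_i$, trivial or not, are the \emph{corners} of $\xi$. Let $\ell(\xi)$ be half the number of corners, those of $w_j$ being counted with weight $x_j$.

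\begin{defn}
An \emph{arc} consists of an occurrence of some $t\in T$, an occurrence of $t^{-1}$, and a \emph{charge} $g\in C$. It has two \emph{sides}. One has label $g$ and leads from the corner before $t$ to the corner after $t^{-1}$. The other has label $g^{-1}$ and leads from the corner before $t^{-1}$ to the corner after $t$.

A \emph{polygon} is a cyclic sequence of corners, each joined to the next by a side of an arc. Its \emph{label} is the product of its corners and of the labels of these sides. It is \emph{trivial} if its label is.

A \emph{diagram} $\D$ is a finite family of polygons with positive rational weights, such that every corner of $w_j$ has total weight $x_j$ and the two sides of every arc have equal total weight. We write $\tau(\D)$ for the weight of the trivial polygons, and $\partial\D$ for $\xi_0$ plus the weighted sum of all labels.
\end{defn}

The definition implies that in every polygon
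\begin{equation}\label{eq-balance}
\#\{\text{corners followed by }t\}=\#\{\text{corners preceded by }t^{-1}\}.
\end{equation}

\begin{prop}\label{prop-diagram}
We have
\[
\scl_G(\xi)=\inf_{\D}\Bigl(\frac{\ell(\xi)-\tau(\D)}2+\scl_B(\partial\D)\Bigr).
\]
\end{prop}
\begin{proof}
Scale $\xi$ to be integral and take $S_n$ as in (S1), with boundary spelling the given words. Make $S_n$ transverse to the hyperplanes dual to $T$, and cut it along the $n\ell(\xi)$ arcs in their preimage. Compose with the retraction $G\to B$ that kills $T$. This gives a surface $S'$ in $BB$ with $\chi(S')=\chi(S_n)+n\ell(\xi)$.

The boundary circles of $S'$ not coming from $\xi_0$ are polygons. With weight $1/n$ each, they form a diagram $\D$. Every disc component of $S'$ is bounded by a trivial polygon, so (S2) gives
\[
-\chi(S_n)\ge n\ell(\xi)-n\tau(\D)+2n\scl_B(\partial\D).
\]

Conversely, take a diagram and clear denominators. Fill $n$ copies of each trivial polygon with discs. Fill the $n$th powers of the other polygons, and of the terms of $\xi_0$, as in (S1). Pair up the sides of each arc and join each pair by a rectangle reading $tgt^{-1}g^{-1}$. The resulting surface bounds $n\xi$, and it has no disc or sphere components. Now apply (S2) and let $n\to\infty$.
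\end{proof}

\section{Graphs with rational stable commutator length}\label{sec-rational}

We prove Theorem~\ref{thmA} by an induction that needs a stronger hypothesis. Let $D$ be a finite directed graph with edges labelled by elements of $G$. A closed path $p$ has a label $\bar p$ and a vector $[p]$ counting its edges. For a non-negative rational circulation $x$ on $D$ whose total label is null-homologous, put
\[
\psi_D(x)=\inf\Bigl\{\scl\Bigl(\sum y_p\bar p\Bigr)\Bigm|\sum y_p[p]=x\Bigr\}.
\]
The infimum is over finite families of closed paths with rational weights $y_p\ge0$. The function $\psi_D$ is non-negative, homogeneous and subadditive.

Call a function on the rational points of a rational polyhedral cone \emph{polyhedral} if it is the maximum of finitely many rational linear functions. Call $G$ \emph{polyhedral} if every $\psi_D$ is. Taking $D$ to be a disjoint union of loops shows that $\scl$ is piecewise rational linear on a polyhedral group.

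\begin{lem}\label{lem-dickson}
Let $G$ be polyhedral, and let $\mathcal P$ be any set of closed paths in $D$ with trivial labels. Then
\[
\kappa(x)=\inf\Bigl\{\scl\Bigl(\sum y_p\bar p\Bigr)-\frac12\sum_{p\in\mathcal P}y_p\Bigm|\sum y_p[p]=x\Bigr\}
\]
is polyhedral.
\end{lem}
\begin{proof}
Equivalently, $\kappa(x)$ is the infimum of $\psi_D(x-\sum y_p[p])-\frac12\sum y_p$ over families in $\mathcal P$. The integer points of the cone $\{\psi_D=0\}$ form a monoid $Z$, which is finitely generated by Gordan's lemma. It contains $[p]$ for every $p\in\mathcal P$.

By Dickson's lemma there is a finite $\mathcal P_0\subseteq\mathcal P$ such that each such $[p]$ lies in $[p_0]+Z$ for some $p_0\in\mathcal P_0$. By subadditivity, replacing $p$ with $p_0$ does not increase the expression being minimised. Thus $\kappa(x)$ is the value of a finite rational linear program with parameter $x$.
\end{proof}

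\begin{prop}\label{prop-closure}
If $G_1$ and $G_2$ are polyhedral, then so are $G_1\times\Z$ and $G_1*G_2$.
\end{prop}
\begin{proof}
By (S3), the function $\psi_D$ for $G_1\times\Z$ is the restriction of the corresponding function for $G_1$ to a rational subspace.

Let $D$ be labelled in $G_1*G_2$. After subdividing and allowing trivial labels, we may assume that $D$ has vertex set $V_1\sqcup V_2$ and edge set $E_1\sqcup E_2$, where the edges in $E_i$ leave $V_i$, enter $V_{3-i}$, and have labels in $G_i$.

Form $D_i$ from $E_i$ by adding a trivially labelled edge $(v_1,v_2,k)$ from $v_{3-i}$ to $v_i$, for all $v_1\in V_1$, $v_2\in V_2$ and $k\in\{1,2\}$. Let $\mathcal P_i$ consist of the closed paths in $D_i$ that have trivial label and use an added edge with $k=i$. Let $\kappa_i$ be the function given by Lemma~\ref{lem-dickson}. We claim that
\[
\psi_D(x)=\min_z\Bigl(\frac{|z|}2+\kappa_1(x|_{E_1},z)+\kappa_2(x|_{E_2},z)\Bigr),
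\]
where $z$ ranges over the weightings of the added edges for which both terms are defined, and $|z|$ is the total weight. The right-hand side is polyhedral, so the claim finishes the proof.

Model $B(G_1*G_2)$ by joining $BG_1$ to $BG_2$ with an interval, which a path in $D$ crosses once at each vertex. Given a family of closed paths in $D$, take $S_n$ as in (S1) and cut it along the arcs in the preimage of the midpoint. Each arc joins a crossing at some $v_1\in V_1$ to a crossing at some $v_2\in V_2$.

Choose a rooted spanning tree in the graph dual to the pieces. This assigns to each piece other than the root its own arc. Give an arc the index $k=i$ if it is assigned to a disc on the $G_i$ side, and give the other arcs any index. The boundary circles of the pieces are now closed paths in $D_1$ and $D_2$. All discs, except perhaps the root, are bounded by paths in $\mathcal P_1\cup\mathcal P_2$. By (S2) and (S4), the right-hand side of the claim is at most $(1-\chi(S_n))/2n$. This proves ``$\ge$''.

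Conversely, take integral multiples of families in $D_1$ and $D_2$ with the same $z$. Fill $n$ copies of each path in $\mathcal P_i$ with discs. Fill the $n$th powers of the other paths as in (S1), using surfaces with $\chi\le0$. Glue along equal added edges to obtain a surface $S$, whose boundary consists of closed paths in $D$.

Each disc on the $G_i$ side meets an arc of index $i$, so distinct discs can be assigned distinct arcs. Hence every component of $S$ has $\chi\le0$, and $\chi^-(S)=\chi(S)$. Now (S2) gives ``$\le$''.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
A graph with at least two vertices and no full $P_4$ is either disconnected or a join \cite{Seinsche}. So $\G$ is a join of graphs $\G_i$, each of which is a point or disconnected. No $\G_i$ contains a full square, since a vertex in another component of $\G_i$ would complete it to $C_4\sqcup K_1$.

Every full subgraph of $\G_i$ with at least two vertices is therefore disconnected or a cone: a join of two incomplete graphs contains a full square. Thus $A_{\G_i}$ is built from the trivial group by free products and direct products with $\Z$. It is polyhedral by Proposition~\ref{prop-closure}. Since $A_\G=\prod A_{\G_i}$, the theorem follows from (S3).
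\end{proof}

\section{A linear program with transcendental value}\label{sec-program}

This section involves no groups.

\begin{defn}
Fix a finite set of \emph{states}. A \emph{token} is a pair $(\sigma,n)$ of a state and an integer. A \emph{rule} has one of the following forms, with fixed states and fixed integers $u,u'\ge1$ and $v,v'$:
\[
\begin{array}{ll}
\text{transition}&(\sigma,um+v)\to(\sigma',u'm+v'),\\
\text{merge}&(\sigma,m_1),(\sigma,m_2)\to(\sigma',m_1+m_2),\\
\text{source}&\varnothing\to(\sigma,v-m),\\
\text{sink}&(\sigma,v+m)\to\varnothing,\\
\text{toll}&(\sigma,n)\to\varnothing.
\end{array}
\]
An \emph{instance} is a choice of the \emph{parameters} $m,m_1,m_2\ge0$, or of $n\in\Z$ for a toll. It \emph{consumes} the tokens on the left and \emph{produces} those on the right.

A \emph{system} is a finite set of rules $\rho$, exactly one of them a toll, with positive integer \emph{frequencies} $f_\rho$. A \emph{run} is a finite family of instances with positive rational weights, in which $\rho$ has total weight $f_\rho$ and each token is produced and consumed with equal weight.
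\end{defn}

We want to minimise the weight of negative tokens consumed by the toll. The next proposition gives a dual solution and matching primal solutions.

\begin{prop}\label{prop-system}
There exist a system, positive integers $X,L,M$, a function $V$ from tokens to $[0,3]$, and numbers $\theta_\rho\in[-1,1]$ with $\sum f_\rho\theta_\rho=X-\alpha$, with the following properties.
\begin{enumerate}
\item Every instance of $\rho$ satisfies
\[
\sum V(\text{consumed})-\sum V(\text{produced})\ge\theta_\rho,
\]
except that for a toll instance with $n<0$ the bound is $\theta_\rho-1$. For a merge, the inequality holds for all integers $m_1,m_2$ with $m_1+m_2\ge0$.
\item There are rationals $\alpha_r\to\alpha$, and for each $r$ a run, such that:
\begin{itemize}
\item the toll consumes $n=-1$ with weight $X-\alpha_r$, consumes $n=0$ with weight $\alpha_r$, and consumes nothing else;
\item every merge instance has $m_1=m_2$, and every token has $n\ge-M$;
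\item the weighted sum of all parameters, and that of $n+M$ over all produced tokens, are at most $L$.
\end{itemize}
\end{enumerate}
\end{prop}

\subsection{The system}
For $j\in\Z/8$ there is a merge from $\ready_j$ to $\test_j$. From $(\test_j,n)$ with $n\ge1$ we execute the following deterministic program.
\begin{enumerate}[\quad 1.]
\item Halt if $7\mid n$ or $13\mid n$.
\item While $3\mid n$, replace $n$ by $91n/3$.
\item Halt unless $n\equiv2\pmod6$. Replace $n$ by $n/2$.
\item If $13\nmid n$, go to step 6. Otherwise repeat the following. While $169\mid n$, replace $n$ by $3n/169$. If now $13\mid n$, divide by $13$ and go to step 5. If not, replace $n$ by $13n/3$ while $3\mid n$.
\item If $j=0$ and $3\nmid n$, pass through the \emph{gate} described below. Otherwise divide by $3$ while $3\mid n$.
\item While $7\mid n$, replace $n$ by $3n/7$. If $j=7$, multiply by $3$. Go to the state $\pre_{j+1}$.
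\end{enumerate}
Each instruction has its own state. It inspects $n$ modulo $7098=2\cdot3\cdot7\cdot169$ and multiplies $n$ by a positive rational. We encode it by one transition for each residue on which it does not halt, taking $u=7098$ and $-7098<v\le0$. The instances with $m\ge1$ execute the program, and the instance with $m=0$ involves only non-positive tokens.

The remaining steps of the program are the transitions
\begin{align*}
E_j&\colon(\pre_j,m)\to(\ready_j,m),\\
R&\colon(\gate^-,2m-1)\to(\gate,2m-1),\\
P&\colon(\gate,m)\to(\gate^+,m).
\end{align*}
The gate consists of $R$ followed by $P$, and leads to step 6. An even token halts at $\gate^-$. We also add a toll at the state $\gate$, a source $S\colon\varnothing\to(\gate,-m)$, and a \emph{start} source $\varnothing\to(\test_0,2-m)$.

The start has frequency $1$, each $E_j$ has frequency $2X$, and all other rules so far have frequency $X$. We choose $X$ below. Put $M=31\cdot7098$, so that all instances of transitions have tokens with $n\ge-M$.

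Call a state \emph{open} unless it is $\gate$ or some $\ready_j$. For each open state $\sigma$, add a source $\varnothing\to(\sigma,-m)$ and a sink $(\sigma,m-M)\to\varnothing$. The source gets the total frequency with which the earlier rules consume $\sigma$, and the sink the total frequency with which they produce it. Rules of frequency zero are omitted.

Put $a_{j,k}=1$ if $j=0$ and $k\in\{1,2,4,8,\dots\}$, and $a_{j,k}=0$ otherwise. Write $k^+=k+1$ if $j=7$, and $k^+=k$ otherwise. Call $n\ge1$ \emph{good of level $k$} if $n=3^kn_0$ with $n_0\equiv1\pmod3$.

\begin{lem}\label{lem-program}
Start the program at $(\test_j,3^kn_0)$, where $n_0\ge1$ and $3\nmid n_0$. Either it halts without using $P$, or it uses $P$ exactly $a_{j,k}$ times and reaches a good token of level $k^+$ in the state $\ready_{j+1}$. It halts if $n_0\equiv1\pmod3$. If $n_0=2$, it reaches $(\ready_{j+1},3^{k^+})$ after $O(k+1)$ steps, through values of size $O(91^k)$.
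\end{lem}
\begin{proof}
Step 2 yields $7^k13^kn_0$, which is congruent to $n_0$ modulo $3$. If step 3 is passed, then $n_0/2\equiv1\pmod3$. For $k\ge1$, step 4 halves the exponent of $13$ until it becomes odd. It then exits with exponent of $13$ equal to zero, and with exponent of $3$ equal to zero precisely when $k$ is a power of two. Step 6 therefore starts from $7^kn_0/2$ and ends at $3^{k^+}n_0/2$. The bounds follow by inspection.
\end{proof}

\subsection{Proof of Proposition~\ref{prop-system}}
Let $v_j(k)\in[0,1]$ be the bounded solution of
\[
2v_j(k)=a_{j,k}+v_{j+1}(k^+).
\]
Then $2v_0(0)=\alpha$.

Put $V(\ready_j,n)=v_j(k)$ if $n$ is good of level $k$. Put $V(\ready_j,0)=0$, and $V(\ready_j,n)=2$ for all other $n$. In the other states put $V=0$ for $n\le0$, except that $V(\gate,0)=1$. For $n\ge1$, follow the program from $(\sigma,n)$. Let $V(\sigma,n)$ be the number of times it uses $P$, which is at most one, plus the value of the ready token it reaches, if there is one. Thus $0\le V\le3$, and $V(\test_j,n)\le2$ by Lemma~\ref{lem-program}.

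Let $\theta=1$ for $P$ and the toll, $\theta=-1$ for $S$, $\theta=-\alpha$ for the start, and $\theta=0$ otherwise. Then $\sum f_\rho\theta_\rho=X-\alpha$. Since $V(\test_0,2)=\alpha$ and $V(\test_0,1)=0$, property (1) is immediate for all rules except merges. For a merge there are three cases.
\begin{itemize}
\item If one input is neither good nor zero, it has value $2$, which suffices.
\item If both inputs are good of the same level $k$, their sum has $3$-adic valuation $k$. By Lemma~\ref{lem-program}, its value is $0$ or $2v_j(k)$.
\item Otherwise the sum is zero or good, and its value in the state $\test_j$ is $0$.
\end{itemize}

For (2), start with $(\test_0,2)$ of weight $1$ and follow the program. At each ready state merge the token with itself, which halves its weight. The token $(\test_j,2\cdot3^k)$ then occurs with weight $2^{-8k-j}$. On reaching $(\test_0,2\cdot3^{r+1})$, send it to the sink. The rule $P$ is used with weight $\alpha_r=\sum_{k\le r}a_{0,k}256^{-k}$.

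By Lemma~\ref{lem-program} and since $91<256$, the total weight of these instances and the weighted sum of their token sizes are bounded independently of $r$. Choose $X$ larger than the bound on the weight.

Bring every transition and merge up to its frequency using the instance with zero parameters. At $\ready_j$, the tokens $0$ produced and consumed in this way have equal weight. At $\gate$, let $S$ produce only $0$. Then $P$ consumes weight $X-\alpha_r$ of these tokens and the toll consumes the other $\alpha_r$. The toll also consumes the tokens $-1$ produced by $R$, which have weight $X-\alpha_r$.

At an open state, the source supplies the non-positive tokens needed and the sink absorbs those produced. By the choice of frequencies, the two have the same weight left over, which we spend on the token $0$. All these additional tokens have bounded size, so a suitable $L$ exists. \qed

\medskip
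We fix this system from now on. Since it has a run, each state $\sigma$ is produced and consumed with the same total frequency, which we denote by $f_\sigma$.

\section{A square and a point}\label{sec-square}

\subsection{A counting inequality}
Let $F=\langle s\rangle*H$ with $H$ free, and let $\lambda\colon H\to[0,1]$ be any function. In a cyclically reduced word, call a corner \emph{positive} if it lies between two letters $s$, and \emph{negative} if it lies between two letters $s^{-1}$. Put
\[
q(g)=\sum_{h\text{ positive}}\lambda(h)-\sum_{h\text{ negative}}\lambda(h^{-1}),
\]
and put $q=0$ on conjugates of $H$. This is a homogeneous class function, which we extend linearly to chains.

\begin{lem}\label{lem-count}
Every null-homologous chain $\xi$ in $F$ satisfies $|q(\xi)|\le4\scl(\xi)$.
\end{lem}
\begin{proof}
Write $\xi$ with cyclically reduced words and take a diagram. By \eqref{eq-balance}, a polygon with $k$ corners has as many positive corners as negative ones. It therefore contributes at most $\lfloor k/2\rfloor$ to $q$.

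Suppose that the polygon is trivial. Then $k\ne1$, because the words are reduced. If $k=2$, its corners are mutually inverse and it contributes $0$. If $k\ge3$, then $\lfloor k/2\rfloor\le k-2$. Summing over polygons gives $q(\xi)\le2\ell(\xi)-2\tau(\D)$. Apply Proposition~\ref{prop-diagram} to $\xi$ and to $-\xi$.
\end{proof}

\subsection{Realising the system}
Let $H$ be free on a letter $b$ and the set of states, and let $B=F\times F$. We represent the token $(\sigma,n)$ by $s\sigma b^n$. The first factor records consumption and the second records production.

Take a stable letter $t_\rho$ for each rule, a second one $t'_\rho$ for each merge, and one letter $t_\sigma$ for each state. Let $G$ be the free product of $B$ with the free group on these letters. Consider the following words.
\[
\begin{array}{lll}
&\text{head word}&\text{loop words}\\[2pt]
\text{transition}&(s\sigma b^v,s\sigma'b^{v'})\,t_\rho&(b^u,b^{u'})\,t_\rho\\
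\text{merge}&(s\sigma,s\sigma')\,t_\rho\,(s\sigma,1)\,t'_\rho&(b,b)\,t_\rho,\quad(b,b)\,t'_\rho\\
\text{source}&(1,s\sigma b^v)\,t_\rho&(1,b^{-1})\,t_\rho\\
\text{sink}&(s\sigma b^v,1)\,t_\rho&(b,1)\,t_\rho\\
\text{toll}&(s\sigma,1)\,t_\rho&\gamma\,t_\rho,\quad\nu\,t_\rho\\
\text{state }\sigma&(s\sigma b^{-M},s\sigma b^{-M})^{-1}\,t_\sigma&(b,b)^{-1}\,t_\sigma
\end{array}
\]
Here $\gamma=(b^{-1},1)$ and $\nu=\gamma^{-12}$. Head words have weight $f_\rho$ or $f_\sigma$. The words $\gamma t_\rho$ and $\nu t_\rho$ have weights $12X$ and $X$, and the other loop words have weight $L$.

Let $\xi$ be the weighted sum of these words, together with multiples of the inverse stable letters and a combination $\xi_0$ of $(b^{\pm1},1)$ and $(1,b^{\pm1})$. We choose these extra terms to make $\xi$ null-homologous. This is possible because the letters $s$ and $\sigma$ already cancel in homology in each factor.

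\begin{prop}\label{prop-square}
We have $\scl_G(\xi)=\frac12(\ell(\xi)-X)+\frac1{24}(X-\alpha)$.
\end{prop}
\begin{proof}
In a polygon, corners of the words in the table alternate with trivial corners of the words $t^{-1}$. A corner followed by $t$ leads in this way to a corner preceded by $t$. Conversely, any family of such cyclic sequences that gives the corners the correct weights is a diagram.

Each polygon thus belongs to a single rule or state. Either it consists of loops only, or it is a concatenation of \emph{blocks}. A block is a head corner followed by loops, or, for a merge, two head corners each followed by loops.

A block of a rule spells an instance of that rule, with the consumed tokens in the first factor and the produced token in the second. A toll block with $n<0$ contains $\gamma$. A polygon of a state has equal coordinates.

A polygon containing a head corner has non-zero $s$-exponent in some factor. Hence every trivial polygon consists of corners $\gamma$ and $\nu$, in the ratio $12:1$.

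\emph{Lower bound.} Take a diagram $\D$, and let $N$ be the weight of $\gamma$ in its toll blocks. Then $\tau(\D)\le X-N/12$. Put $\lambda(\sigma b^n)=V(\sigma,n)/3$ and $\lambda=0$ elsewhere, and let $Q=q\circ\pr_1-q\circ\pr_2$. Then $Q$ vanishes on $\xi_0$, on polygons of loops and on polygons of states. Proposition~\ref{prop-system}(1) therefore gives $3Q(\partial\D)\ge X-\alpha-N$. By Lemma~\ref{lem-count},
\[
\scl_B(\partial\D)\ge\frac{Q(\partial\D)}8\ge\frac{X-\alpha-N}{24}.
\]
The terms in $N$ cancel in Proposition~\ref{prop-diagram}, which gives the lower bound.

\emph{Upper bound.} Take the $r$th run. Use a one-block polygon for each instance. For each token, use a one-block polygon of its state, with the weight with which the token is produced. There are enough loops by the choice of $L$. The toll uses $\gamma$ with weight $X-\alpha_r$. Put the remaining corners $\gamma$ into polygons $\gamma^{12}\nu$, and let each remaining loop be a polygon by itself. Then $\tau(\D)=X-(X-\alpha_r)/12$.

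In each factor, the tokens cancel against the polygons of the states. For merges this uses $m_1=m_2$, which makes the first coordinate a square. What remains of $\partial\D$ in each factor is a null-homologous multiple of $b$, hence zero. So $\scl_B(\partial\D)=0$ by (S3). Let $r\to\infty$.
\end{proof}

\subsection{Proof of Theorem~\ref{thmB}}
It remains to reduce the ranks and to pass from a chain to an element.

\begin{lem}\label{lem-embed}
For all $n,r\ge2$, there is a homomorphism $(F_n\times F_n)*F_r\to(F_2\times F_2)*\Z$ that preserves the $\scl$ of every null-homologous chain.
\end{lem}
\begin{proof}
By the random isometry theorem of Calegari and Walker \cite{CW}, there is an injective homomorphism $\iota\colon F_n*F_r\to F_2$ preserving the $\scl$ of all null-homologous chains. Put $B'=(F_n\times F_n)*F_r$. Define $\varphi\colon B'\to F_2\times F_2$ by $(g,h)\mapsto(\iota g,\iota h)$ on $F_n\times F_n$, and by $x\mapsto(\iota x,\iota x)$ on $F_r$.

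The map $\varphi$ is injective on each of these two free factors. If $\eta$ and $\eta'$ are null-homologous chains in the two factors, then (S3) and (S4) give
\[
\scl\varphi(\eta+\eta')=\max_i\bigl(\scl(\pr_i\eta)+\scl(\eta')\bigr)=\scl(\eta+\eta').
\]

Map $B'$ to $B'*\langle t\rangle$ by conjugating $F_r$ by $t$ and fixing $F_n\times F_n$. This map has a left inverse, so it preserves $\scl$. Write a chain in its image using cyclically reduced words. Every polygon then has all of its corners in $F_n\times F_n$ or all of them in $F_r$. Applying $\varphi$ to the corners therefore changes neither $\tau(\D)$ nor $\scl(\partial\D)$. Proposition~\ref{prop-diagram} finishes the proof.
\end{proof}

Replacing weights by powers, write the chain of Proposition~\ref{prop-square} as $g_1+\dots+g_m$ with all $g_i\neq1$. Adjoin free letters $z_2,\dots,z_m$ to $G$, and put
\[
g=g_1\prod_{i\ge2}z_ig_iz_i^{-1}.
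\]
With the $z_i$ as stable letters, the label of every polygon of $g$ is a positive power of some $g_i$. Proposition~\ref{prop-diagram} gives $\scl(g)=\scl(\xi)+(m-1)/2$, which is Calegari's self-product formula \cite{CalBook}. The image of $g$ under Lemma~\ref{lem-embed} proves Theorem~\ref{thmB}. \qed

\section{The path on four vertices}\label{sec-path}

Let $a,b,c,d$ be the vertices of $P_4$, in order. We apply Proposition~\ref{prop-diagram} with $B=\langle a,c\rangle\times\langle b\rangle$, $C=\langle c\rangle$ and $T=\{d\}$. Tokens will now be charges of arcs, and instances will be trivial polygons.

\subsection{The element}
By a \emph{symbol} we mean one of the elements $a^ica^{-i}$ with $i\ge1$. Distinct symbols, together with $c$, freely generate a free group. We choose distinct symbols as we need them, beginning with $x,x',e,y,\bar y$ and with $\mu_\sigma,\bar\mu_\sigma$ for each state. Put
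\[
\langle n\rangle=yc^ny^{-1},\qquad[n]=\bar yc^n\bar y^{-1},\qquad I_\sigma(n)=\mu_\sigma\langle n\rangle,\qquad O_\sigma(n)=[-n]\,\bar\mu_\sigma.
\]

Each place for a token in a rule is a \emph{port}. A port is an input or an output. It has a state $\sigma$, and carries a value $um+v$ with its own parameter $m$. For the three ports of a merge, $u=1$ and $v=0$. Put $\beta=1$ on the inputs and $\beta=-1$ on the output of each transition and merge, and put $\beta=0$ on all other ports. For a rule other than the toll, the instances are then the choices of parameters $m\ge0$ with $\sum\beta m=0$.

Order the ports of each rule cyclically. Give each port two symbols $k,j$, and let $k_+$ be the symbol $k$ of the next port. Each port has the following three \emph{letters}.
\[
\begin{array}{llll}
&\text{opening}&\text{closing}&\text{loop}\\[2pt]
\text{input}&kj\langle-v\rangle\mu_\sigma^{-1}&j^{-1}k_+^{-1}&kj\langle-u\rangle j^{-1}k^{-1}b^\beta\\
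\text{output}&kj[v]&\bar\mu_\sigma^{-1}j^{-1}k_+^{-1}&kj[u]j^{-1}k^{-1}b^\beta
\end{array}
\]
The port of the toll has $v=0$ and two loops: $\gamma$ with $u=-1$, and $\nu$ with $u=72$. Thus $\gamma^{72}\nu=1$. The opening letter of the first port of a rule is its \emph{leading} letter. For $n=um+v$ we have
\begin{equation}\label{eq-port}
\text{loop}^m\cdot\text{opening}\cdot I_\sigma(n)\cdot\text{closing}=kk_+^{-1}b^{\beta m}
\end{equation}
at an input, and the same identity with $O_\sigma(n)$ at an output. For an instance, the product of these expressions over all ports is trivial.

We also use two \emph{idle} letters $o=k_1c^{p_1}k_1^{-1}$ and $o'=k_2c^{p_2}k_2^{-1}b^{p_3}$, with new symbols $k_1,k_2$ and with $p_1p_2\neq0$. Put $t=dxd$ and $z=dx'de$. Let $w=o\,t\,w'\,o$, where $w'$ is the product, in any order, of the following words:
\begin{itemize}
\item $ht$, taken $f_\rho$ times, for each opening or closing letter $h$ of each rule $\rho$;
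\item $\gamma t$ taken $72X$ times, $\nu t$ taken $X$ times, and $ht$ taken $L$ times for each other loop $h$;
\item $o't$, taken once;
\item $(\mu_\sigma y)\,d\,(\bar y^{-1}\bar\mu_\sigma)\,t$ and $\bar y\,d^{-1}\,y^{-1}\,t$, each taken $f_\sigma$ times, for each state $\sigma$.
\end{itemize}
Let $N$ be the number of factors $t$ in $w$, and put
\[
g=w\,z\,t^{-N}z^{-1}.
\]
The exponent sums of $a$ and $d$ in $g$ vanish. We choose $p_1,p_2,p_3$ so that those of $b$ and $c$ vanish too.

The letters $d^{\pm1}$ inside $t^{\pm1}$ and $z^{\pm1}$ are \emph{link letters}, and the others are \emph{port letters}. An arc of charge $c^n$ between port letters is a \emph{token arc}. If its letter $d$ belongs to the state $\sigma$, then its two sides, together with their adjacent corners, read $I_\sigma(n)$ and $O_\sigma(n)$. We say that it carries the token $(\sigma,n)$.

Put $f=\sum f_\rho$. Theorem~\ref{thmC} follows from the next proposition.

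\begin{prop}\label{prop-path}
We have $\scl(g)=\frac12(\ell(g)-N-1-f-X)+\frac1{144}(X-\alpha)$.
\end{prop}

\subsection{The upper bound}
A pair of pants shows that $\scl(g)\le\scl(\xi)+\frac12$, where $\xi=w+Nt^{-1}$. Note that $\ell(\xi)=\ell(g)-2$. We build a diagram for $\xi$ from the $r$th run, spreading weights evenly over equal corners.

Join each $t$ to $t^{-1}$ by two arcs of trivial charge that enclose a bigon with corners $x$ and $x^{-1}$. These bigons have total weight $N$. The other sides of their arcs let us pass from any corner before a factor $t$, through the trivial corner of $t^{-1}$, to any corner after a factor $t$.

In this way, form for each instance the trivial polygon given by \eqref{eq-port}. These polygons have total weight $f$. The two sides of each token arc have equal weight, because a run produces and consumes each token equally.

Put the unused corners $\gamma$ into trivial polygons $\gamma^{72}\nu$, of total weight $X-(X-\alpha_r)/72$. Let each remaining loop or idle corner be a polygon by itself. Each of these is conjugate to a power of $c$ times a power of $b$, so $\scl_B(\partial\D)=0$. Proposition~\ref{prop-diagram} gives the upper bound as $r\to\infty$.

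\subsection{The lower bound}
Take any diagram for $g$. After clearing denominators, regard it as a finite list of polygons using every corner $n$ times, and fix a pairing between the sides of each arc. Since $\scl_B\ge0$, it suffices to show that the number of trivial polygons is at most
\begin{equation}\label{eq-goal}
n\Bigl(N+1+f+X-\frac{X-\alpha}{72}\Bigr).
\end{equation}

The \emph{mass} of a polygon is the number of its corners that are $x$, $x'$ or a leading letter. The total mass is $n(N+1+f)$.

\begin{lem}\label{lem-trivial}
A trivial polygon has the following properties.
\begin{enumerate}
\item It contains no idle letter, and it contains all opening and closing letters of any given rule equally often.
\item If it does not contain the leading letter of $\rho$, then it contains no loop of $\rho$. The exception is the toll, where it contains $72$ corners $\gamma$ for each corner $\nu$.
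\item If it contains no leading letter and no $\gamma$, then its mass is positive. If this mass is $1$, it is a bigon with corners $x,x^{-1}$ or $x',x'^{-1}$, and both of its arcs have trivial charge.
\end{enumerate}
\end{lem}
\begin{proof}
The exponent sums of the symbols $k$ and $j$ show that the opening and closing letters of a rule occur equally often.

Let $k$ belong to an idle letter, or to a port whose rule has no opening or closing letter in the polygon. Kill $b$ and all symbols except $k$. The label becomes a word in $c$ and $kck^{-1}$, which are free, so the exponent sum of $kck^{-1}$ vanishes. This proves (1) and (2).

In (3), the polygon contains no letters at all. The exponent sums of $\mu_\sigma$ and $\bar\mu_\sigma$, and then those of $y$ and $\bar y$, exclude the corners next to port letters. So all corners are among $x^{\pm1},x'^{\pm1},e^{\pm1},1$.

Of these, the corners followed by $d$ are $x$ and $x'$. The corners preceded by $d^{-1}$ are $x^{-1}$, $x'^{-1}$, $e^{-1}$ and $1$. Since the exponent sums of $x$ and $x'$ vanish, \eqref{eq-balance} excludes $e^{-1}$ and $1$. The exponent sum of $e$ then excludes $e$. Statement (3) follows, because $xc^mx^{-1}c^{m'}=1$ forces $m=m'=0$, and likewise for $x'$.
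\end{proof}

Call a trivial polygon \emph{spare} if it contains $\gamma$ but no leading letter. It then has at least $72$ corners $\gamma$. Call a trivial polygon \emph{regular} if it has mass $1$ and is not spare. A regular polygon is either a bigon as in Lemma~\ref{lem-trivial}(3), or it has one leading letter and no corner $x^{\pm1}$ or $x'^{\pm1}$.

Let $\Delta$ be the total mass of the polygons that are not regular. A trivial polygon that is neither regular nor spare has mass at least $2$. Therefore
\begin{equation}\label{eq-count}
\#\{\text{trivial polygons}\}\le n(N+1+f)-\frac\Delta2+\#\{\text{spare polygons}\}.
\end{equation}

Call an arc \emph{sound} if it is a token arc or borders a regular bigon. At most $\Delta$ corners $x$ or $x'$ lie outside regular bigons, and the same holds for their inverses. Each link letter is adjacent to one corner $x^{\pm1}$ or $x'^{\pm1}$. Hence at most $4\Delta$ arcs are not sound.

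Call a regular polygon \emph{faithful} if it has a leading letter and all of its arcs are sound. At most $\Delta+8\Delta=9\Delta$ leading letters lie outside faithful polygons.

\begin{lem}\label{lem-faithful}
Let a faithful polygon have the leading letter of $\rho$. Then the tokens on its input and output sides form an instance of $\rho$, except that the inputs of a merge may be any integers with non-negative sum. If $\rho$ is the toll and the token is negative, the polygon contains $\gamma$.
\end{lem}
\begin{proof}
The arcs at link letters have trivial charge. By Lemma~\ref{lem-trivial}, the polygon is made up of the following:
\begin{itemize}
\item one copy of each opening and closing letter of $\rho$, and some loops of $\rho$;
\item expressions $I_\sigma(n)$ and $O_\sigma(n)$ coming from token arcs;
\item corners $1$ and $e^{\pm1}$;
\item if $\rho$ is not the toll, possibly corners $\gamma$ and $\nu$ in the ratio $72:1$.
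\end{itemize}
The exponent sums of $\mu_\sigma$ and $\bar\mu_\sigma$ show that there is one expression $I_\sigma$ or $O_\sigma$ for each port of $\rho$, with the correct state.

Let $m$ be the number of loops of a given port. The exponent sum of $b$ gives $\sum\beta m=0$. Now kill $b$ and all symbols except $y$ and $\bar y$. The label becomes a word in the free elements $\langle1\rangle$ and $[1]$. Their exponent sums show that the input tokens sum to $\sum(um+v)$, taken over the input ports, and similarly for the output. For the toll, the token equals $72\,\#\nu-\#\gamma$. These are the required relations.
\end{proof}

Let $N_\gamma$ be the number of corners $\gamma$ in faithful polygons. Sum the inequality of Proposition~\ref{prop-system}(1) over these polygons. Since $|\theta_\rho|\le1$, we obtain
\[
\sum V(\text{consumed})-\sum V(\text{produced})+N_\gamma\ge n(X-\alpha)-9\Delta.
\]
A token arc with both sides in faithful polygons contributes zero to the left-hand side.

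The corners $\bar y^{-1}\bar\mu_\sigma$ are as numerous as the leading letters of rules with an output. Hence at most $9\Delta$ of them lie outside faithful polygons. So at most $9\Delta$ token arcs have their input side, but not their output side, in a faithful polygon. As $0\le V\le3$, we conclude that
\[
N_\gamma\ge n(X-\alpha)-36\Delta.
\]
The number of spare polygons is thus at most
\[
\frac{72nX-N_\gamma}{72}\le nX-\frac{n(X-\alpha)}{72}+\frac\Delta2.
\]
Substituting this in \eqref{eq-count} gives \eqref{eq-goal}. This proves Proposition~\ref{prop-path}, and with it Theorem~\ref{thmC}. \qed

\subsection{Proof of Theorem~\ref{thmD}}
Clearly (1) implies (2), and (2) implies (3). Theorem~\ref{thmA} says that (4) implies (1). The RAAG of a full subgraph is a retract of $A_\G$, so its inclusion preserves $\scl$ by (S2). Since $\alpha$ is transcendental, Theorems~\ref{thmB} and~\ref{thmC} show that (3) implies (4). \qed

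\end{document}
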